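# Sharp convergence rates for the quasi-periodic homogenization of convex Hamilton–Jacobi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal rate of homogenization for convex first-order Hamilton–Jacobi equations in quasi-periodic media, in every dimension and for every nonresonant frequency matrix. The upper and lower bounds agree up to constants at every scale. For almost every choice of $N>d$ frequencies in $\mathbb R^d$, the optimal exponent is $d/N$ for Lipschitz Hamiltonians and $2d/(N+d)$ for smooth, locally uniformly convex ones. The proof adapts an idea of Braides, Dal Maso and Le Bris: a good competitor is selected by averaging over translates of an almost optimal path.

## 1. Introduction

Let $g$ be bounded and Lipschitz, and let $u^\varepsilon$ be the viscosity solution of
$$
u^\varepsilon_t+H(x/\varepsilon,Du^\varepsilon)=0\quad\text{in }\mathbb R^d\times(0,\infty),\qquad u^\varepsilon(\cdot,0)=g .
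$$
Write $B_R$ for the closed ball of radius $R$ about the origin. Throughout, $H$ is bounded and uniformly continuous on each $\mathbb R^d\times B_K$, convex in $p$, and coercive in $p$ uniformly in $x$. It is also almost periodic: for every $K$,
$$
\omega_K(R):=\sup_{y}\ \min_{|z|\le R}\ \sup_{x\in\mathbb R^d,\,|p|\le K}|H(x+y,p)-H(x+z,p)|\to0\quad\text{as }R\to\infty .
$$
By Ishii's theorem ([I]; see also [T] and [ACS, §8]), $u^\varepsilon$ converges locally uniformly to the solution of an effective equation $u_t+\overline H(Du)=0$ with $u(\cdot,0)=g$. We study
$$
\operatorname{Err}(\varepsilon,t):=\sup_x|u^\varepsilon(x,t)-u(x,t)|.
$$

The main case is the quasi-periodic one, $H(x,p)=\mathbf H(Ax,p)$. Here $\mathbf H$ is continuous on $\mathbb T^N\times\mathbb R^d$, with $\mathbb T^N=\mathbb R^N/\mathbb Z^N$. The $N\times d$ matrix $A$ is always assumed *nonresonant*: $A^{\mathsf T}k\ne0$ for all $k\in\mathbb Z^N\setminus\{0\}$. Equivalently, $A\mathbb R^d$ is dense in $\mathbb T^N$. It is *$\tau$-Diophantine* if $|A^{\mathsf T}k|\ge\kappa|k|^{-\tau}$ for all such $k$ and some $\kappa>0$.

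### 1.1 Previous results

For periodic $H$, Capuzzo-Dolcetta and Ishii [CI] obtained the rate $\varepsilon^{1/3}$. For convex periodic $H$, after work of Mitake–Tran–Yu [MTY] and Cooperman [C], Tran and Yu [TY] proved the optimal rate $\varepsilon$ using Burago's curve-cutting lemma [B]. Beyond periodicity, the best results we know of are the following, stated at a fixed time.

* **Armstrong, Cardaliaguet and Souganidis** [ACS, §8] treat almost periodic $H$ in any dimension, without convexity. Their bound has order $\varepsilon^{1/3}+\eta(\varepsilon^{1/3})$, where $\eta(\delta)\asymp\inf_R(\delta R+\omega_K(R))$. For Lipschitz $\mathbf H$ and $\tau$-Diophantine $A$, this gives $\varepsilon^{1/(3+3\tau)}$.

* **Hu, Tu and Zhang** [HTZ] treat $d=1$ and $\mathbf H=\frac12p^2-V(\theta)$. Their model, which goes back to Lions and Souganidis [LS], has $N=2$, $\tau=1$ and
$$
V_\alpha(\theta)=(2-\sin2\pi\theta_1-\sin2\pi\theta_2)^\alpha. \tag{1}
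$$
They bound $u^\varepsilon-u$ above by $C\varepsilon^{(\alpha-2)/(3\alpha-2)}$ for $\alpha>2$, and by $C/|\log\varepsilon|$ for $\alpha=2$. They ask whether the resulting rate $\varepsilon^{1/4}$ for $\alpha=6$ is optimal [HTZ, Remark 1].

* **Tu, Zhang and Zhu** [TZZ] treat the same one-dimensional Hamiltonians. They prove $u^\varepsilon-u\ge-C\varepsilon^{1/(2\tau)}$ for Lipschitz $V$, and $u^\varepsilon-u\ge-C\varepsilon^{1/\tau}|\log\varepsilon|$ for $V\in C^2$ with nondegenerate minima. Their bound in the other direction is $C\varepsilon^{\beta/(2\tau(1+\beta))}$ and assumes $\overline H\in C^{1,\beta}$.

These results leave the optimal order of the error open, even in one dimension.

### 1.2 New results

Constants $C,c>0$ may depend on the Hamiltonian, the frequencies, the exponents and $\operatorname{Lip}g$, but never on $\varepsilon$ or $t$.

**Theorem 1.** *There is $K=K(H,\operatorname{Lip}g)$ such that, for all $\varepsilon,t>0$,*
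$$
\operatorname{Err}(\varepsilon,t)\le 2(d+2)(2d+3)\inf_{R>0}\big(K\varepsilon R+t\,\omega_K(R)\big).
$$

For convex $H$, this replaces $\varepsilon^{1/3}+\eta(\varepsilon^{1/3})$ by $\eta(\varepsilon)$. For periodic $H$ it recovers [TY].

In the quasi-periodic case, write $\|\theta\|=\operatorname{dist}(\theta,\mathbb Z^N)$ and define
$$
\rho(R)=\max_{\theta\in\mathbb T^N}\min_{|z|\le R}\|Az-\theta\|,\qquad
\mathcal E_s(\varepsilon,t)=\inf_{R>0}\big(\varepsilon R+t\rho(R)^s\big).
$$
The covering radius $\rho$ is continuous, nonincreasing, and tends to $0$.

**Theorem 2 (upper bound).** *Assume one of the following.*

* (a) *$0<s\le1$, and $\mathbf H$ is $C^{0,s}$ in $\theta$, locally uniformly in $p$.*
* (b) *$1<s\le2$, and $\mathbf H=H_0(\theta,p)-V(\theta)$ with $V\in C^{1,s-1}(\mathbb T^N)$. Here $H_0$ is either independent of $\theta$, or $C^2$ with $D^2_{pp}H_0>0$.*

*Then $\operatorname{Err}(\varepsilon,t)\le C\mathcal E_s(\varepsilon,t)$ for all $\varepsilon,t>0$.*

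In particular, every $C^2$ Tonelli Hamiltonian is covered with $s=2$. No regularity of $\overline H$ is assumed.

**Theorem 3 (matching lower bound).** *Let $N>d$ and $s>0$. Let $V\in C(\mathbb T^N)$ satisfy $V(\theta_*)=0$ and $V(\theta)\ge c_0\|\theta-\theta_*\|^s$ for some $\theta_*$ and $c_0>0$. For $\mathbf H=\frac12|p|^2-V$ and $g=0$,*
$$
\operatorname{Err}(\varepsilon,t)\ge c\,\mathcal E_s(\varepsilon,t)\qquad\text{for all }\varepsilon,t>0.
$$

Put
$$
S(\theta)=\sum_{j=1}^N\sin^2\pi\theta_j,\qquad\text{so that}\qquad 4\|\theta\|^2\le S(\theta)\le\pi^2\|\theta\|^2 .
$$
For $0<s\le2$, the potential $V=S^{s/2}$ satisfies the hypotheses of both theorems. So Theorem 2 is sharp for every $s$ and every $A$ with $N>d$. Moreover, $\mathcal E_2$ is the exact order, for $g=0$, for every $C^2$ potential with a unique, nondegenerate global minimum. Since $S$ is a trigonometric polynomial, further smoothness does not improve the rate.

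**Corollary 4 (exponents).** *Let $N>d$ and $\tau_0=(N-d)/d$.*

1. *In Theorem 2, if $A$ is $\tau$-Diophantine, then $\operatorname{Err}(\varepsilon,t)\le Ct\,(\varepsilon/t)^{s/(s+\tau)}$.*
2. *In Theorem 3, for every $A$, $\operatorname{Err}(\varepsilon,t)\ge ct\,(\varepsilon/t)^{s/(s+\tau_0)}$ whenever $\varepsilon\le t$.*
3. *Almost every $A$ is $\tau$-Diophantine for all $\tau>\tau_0$. For such $A$, the supremum of the valid exponents is $d/N$ in the Lipschitz class and $2d/(N+d)$ in the Tonelli class.*

In periodic media, uniform convexity plays no role in the optimal rate. In quasi-periodic media it does.

**Theorem 5.** *Let $A$ be injective and $d<N\le2d$. There is a $C^\infty$ Hamiltonian $\mathbf H$, convex and superlinear in $p$, such that $\operatorname{Err}(\varepsilon,t)\ge c\,\mathcal E_1(\varepsilon,t)$ for $g=0$ and all sufficiently large $t/\varepsilon$.*

We also settle the model (1) for every $\alpha$.

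**Theorem 6.** *Let $d=1$, $N=2$, let $A$ be $1$-Diophantine, and let $\mathbf H=\frac12p^2-V_\alpha$ with $\alpha>0$. For $\varepsilon\le t$,*
$$
\operatorname{Err}(\varepsilon,t)\le Ct\,(\varepsilon/t)^{2\alpha/(2\alpha+1)}.
$$
*For $g=0$, the reverse inequality holds with a constant $c>0$.*

So the question in [HTZ] has a negative answer: the optimal rate for $\alpha=6$ is $\varepsilon^{12/13}$.

Finally, Burago [B] proved that a periodic Riemannian distance stays within a bounded distance of a norm. The quasi-periodic counterpart is the following.

**Corollary 7.** *Let $G$ be a $C^2$ map from $\mathbb T^N$ to the positive definite $d\times d$ matrices, and let $\mathsf d$ be the distance of the metric $G(Ax)$. There is a norm $|\cdot|_{\rm st}$ such that*
$$
\big|\mathsf d(x,y)-|x-y|_{\rm st}\big|\le C\mathcal E_2(1,|x-y|).
$$
*If $N>d$, this order is attained by the metric $(1+S(Ax))(dx_0^2+|dx|^2)$ on $\mathbb R\times\mathbb R^d$.*

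Sharpness always refers to the two-sided error. The one-sided quantity $u-u^\varepsilon$ can be smaller, as the bound of [TZZ] for nondegenerate minima shows when $\tau<2$. We do not treat nonconvex Hamiltonians.

### 1.3 Method

Braides, Dal Maso and Le Bris [BDL] show that certain nonnegative defects do not change the homogenized limit. They replace each piece of an almost optimal path by a parallel translate, choose the translate by averaging so that the defect contributes little, and reconnect the endpoints.

We apply this device to a different defect: the mismatch between two translates of the same medium. Nearby translates of a quasi-periodic medium can be weighted so that their mismatches with a distant translate cancel to first order. Any path of duration $T$ can then be moved anywhere at cost $O(R+T\rho(R)^2)$.

We combine this with curve cutting in the spirit of [B, TY] to show that the minimal action at a single time scale is almost convex in the displacement. This avoids any sum over scales. The lower bounds quantify the flat-spot obstruction identified in [LS, ACS].

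## 2. A control formula with linear growth

We use the following standard facts. For the first two, see [T]. All curves are absolutely continuous.

**(F1)** The solution $u^\varepsilon$ is Lipschitz, and $|Du^\varepsilon|\le K$ for some $K=K(H,\operatorname{Lip}g)>0$. We fix this $K$.

**(F2)** If $H$ is superlinear in $p$, uniformly in $x$, and $H^*$ is its Legendre transform in $p$, then
$$
u^\varepsilon(x,t)=\inf_{\gamma(t)=x}\Big\{g(\gamma(0))+\int_0^tH^*(\gamma/\varepsilon,\dot\gamma)\Big\}.
$$

**(F3)** (Hobby–Rice [HR].) If $F\in L^1([0,T];\mathbb R^n)$, then $[0,T]$ can be partitioned into at most $n+1$ intervals so that the union $P$ of some of them satisfies $\int_PF=\frac12\int_0^TF$.

Define
$$
L(x,v)=\max_{|p|\le K}\big(p\cdot v-H(x,p)\big),\qquad \mathcal A(\gamma)=\int L(\gamma,\dot\gamma).
$$
Let $m(T,a,b)$ be the infimum of $\mathcal A$ over curves from $a$ to $b$ of duration $T$. With $M=\sup_{\mathbb R^d\times B_K}|H|$, we have
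$$
\big|L(x,v)-K|v|\big|\le M. \tag{2}
$$
In particular, $m$ is finite and $m\ge-MT$. It is subadditive under concatenation.

**Lemma 8.** *The function $m(T,a,b)$ is $K$-Lipschitz in each of $a$ and $b$, and*
$$
u^\varepsilon(x,t)=\inf_y\big\{g(y)+\varepsilon\,m(t/\varepsilon,y/\varepsilon,x/\varepsilon)\big\}. \tag{3}
$$

*Proof.* Adding $(1-r/\sigma)_+z$ to a curve $\gamma(r)$ moves its initial point by $z$. By (2), this increases the action by at most $K|z|+2M\sigma$. Letting $\sigma\to0$ gives the Lipschitz bound in $a$. The bound in $b$ is proved in the same way.

By (F1), $u^\varepsilon$ also solves the equation with the superlinear convex Hamiltonian $H+(|p|-K)_+^2$. Its Legendre transform is at least $L$, so (F2) and rescaling give "$\ge$" in (3).

For the converse, let $w$ be a space-time mollification of $u^\varepsilon$ at scale $\sigma$. Then $|Dw|\le K$. By Jensen's inequality and the uniform continuity of $H$, we have $w_t+H(x/\varepsilon,Dw)\le o(1)$ as $\sigma\to0$, uniformly on $\mathbb R^d\times(\sigma,\infty)$. Along any curve, therefore,
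$$
\frac{d}{dr}w(\gamma(r),r)\le L(\gamma/\varepsilon,\dot\gamma)+o(1).
$$
Integrate over $[\sigma,t]$, let $\sigma\to0$, and rescale. ∎

## 3. Averaging over translates

Call a pair $(R,\delta)$ of nonnegative numbers *admissible* if, for every $y\in\mathbb R^d$, there are finitely many $z_i\in B_R$ and weights $\lambda_i\ge0$ with sum $1$ such that
$$
\sum_i\lambda_iL(x+z_i,v)\le L(x+y,v)+\delta\qquad\text{for all }x,v\in\mathbb R^d. \tag{4}
$$

**Proposition 9.** *If $(R,\delta)$ is admissible, then*
$$
\operatorname{Err}(\varepsilon,t)\le(2d+3)\big(2(d+2)K\varepsilon R+\delta t\big).
$$

*Proof.* **Step 1: moving a curve.** Let $\gamma:[0,\sigma]\to\mathbb R^d$ have displacement $\xi=\gamma(\sigma)-\gamma(0)$. We claim that, for every $a$,
$$
m(\sigma,a,a+\xi)\le\mathcal A(\gamma)+2KR+\delta\sigma. \tag{5}
$$
Apply (4) with $y=\gamma(0)-a$, $x=\gamma(r)-y$ and $v=\dot\gamma(r)$. Integrating in $r$ gives
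$$
\sum_i\lambda_i\,\mathcal A(\gamma-y+z_i)\le\mathcal A(\gamma)+\delta\sigma .
$$
So one of the translates $\gamma-y+z_i$ has action at most $\mathcal A(\gamma)+\delta\sigma$. It joins $a+z_i$ to $a+\xi+z_i$, and Lemma 8 gives (5).

Now fix $T>0$ and put
$$
E=2(d+2)KR+\delta T,\qquad f(\xi)=\inf_a m(T,a,a+\xi).
$$
The function $f$ is finite and $K$-Lipschitz. By (5),
$$
f(\xi)\le m(T,a,a+\xi)\le f(\xi)+E\qquad\text{for all }a,\xi. \tag{6}
$$

**Step 2: midpoint convexity up to $E$.** Let $\gamma_1,\gamma_2$ be curves on $[0,T]$ with displacements $\xi_1,\xi_2$. Apply (F3) to the $\mathbb R^{d+1}$-valued function
$$
F=\big(\dot\gamma_1-\dot\gamma_2,\ L(\gamma_1,\dot\gamma_1)-L(\gamma_2,\dot\gamma_2)\big).
$$
Keep $\gamma_1$ on the intervals in $P$, and $\gamma_2$ on the others. This gives at most $d+2$ arcs. Their total duration is $T$, their total displacement is $\frac12(\xi_1+\xi_2)$, and their total action is $\frac12(\mathcal A(\gamma_1)+\mathcal A(\gamma_2))$.

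Use (5) to place the arcs end to end. The extra cost is at most $E$. Taking infima over $\gamma_1$ and $\gamma_2$ gives
$$
f\Big(\frac{\xi_1+\xi_2}2\Big)\le\frac{f(\xi_1)+f(\xi_2)}2+E. \tag{7}
$$

**Step 3: arbitrary averages.** This is the classical argument for approximately convex functions; compare [HU]. The continuous function
$$
\psi(\lambda)=f\big((1-\lambda)\xi_1+\lambda\xi_2\big)-(1-\lambda)f(\xi_1)-\lambda f(\xi_2)
$$
vanishes at $0$ and $1$. Let $\lambda_0$ maximize it on $[0,1]$. By symmetry we may assume $\lambda_0\le\frac12$. Then (7) gives
$$
\psi(\lambda_0)\le\tfrac12\psi(2\lambda_0)+E\le\tfrac12\psi(\lambda_0)+E,
$$
so $\psi\le2E$. By induction, Jensen's inequality for $f$ holds for convex combinations of $k$ points with error at most $2(k-1)E$.

Given $\xi_1,\dots,\xi_n$, Carathéodory's theorem writes the mean of the points $(\xi_i,f(\xi_i))\in\mathbb R^{d+1}$ as a convex combination of at most $d+2$ of them. Hence, for every $n$,
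$$
f\Big(\frac1n\sum_i\xi_i\Big)\le\frac1n\sum_if(\xi_i)+2(d+1)E. \tag{8}
$$

**Step 4: conclusion.** Cut any curve from $na$ to $nb$ of duration $nT$ into $n$ arcs of duration $T$. Their mean displacement is $b-a$, so (8) gives the first inequality in
$$
f(b-a)-2(d+1)E\le\tfrac1n\,m(nT,na,nb)\le f(b-a)+E .
$$
The second follows from (6) by concatenation. Using (6) once more,
$$
\big|m(T,a,b)-\tfrac1n\,m(nT,na,nb)\big|\le(2d+3)E .
$$
Take $T=t/\varepsilon$. By (3), $|u^\varepsilon(x,t)-u^{\varepsilon/n}(x,t)|\le(2d+3)\varepsilon E$ for all $x$ and $n$. Let $n\to\infty$. ∎

## 4. The upper bounds

**Proof of Theorem 1.** We have
$$
|L(x+y,v)-L(x+z,v)|\le\max_{|p|\le K}|H(x+y,p)-H(x+z,p)|.
$$
So $(R,\omega_K(R))$ is admissible, using a single translate. Apply Proposition 9. ∎

**Proof of Theorem 2.** In case (a), $\omega_K(R)\le C\rho(R)^s$ and Theorem 1 applies. In case (b), write $L(x,v)=\mathbf L(Ax,v)$, where
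$$
\mathbf L=L_0+V,\qquad L_0(\theta,v)=\max_{|p|\le K}\big(p\cdot v-H_0(\theta,p)\big).
$$

**Step 1: semiconcavity.** We claim that for each $(\theta,v)$ there is $q\in\mathbb R^N$ with
$$
\mathbf L(\theta+h,v)\le\mathbf L(\theta,v)+q\cdot h+C|h|^s\qquad(|h|\le\sqrt N), \tag{9}
$$
where $C$ is independent of $\theta$ and $v$. The term $V$ satisfies such a bound by Taylor's formula. It remains to treat $L_0$ when $H_0$ is $C^2$ and $D^2_{pp}H_0>0$.

Let $p_0$ be the maximizer defining $L_0(\theta,v)$. For $p\in B_K$, uniform convexity and Taylor's formula give
$$
p\cdot v-H_0(\theta,p)\le L_0(\theta,v)-c|p-p_0|^2,
$$
$$
H_0(\theta+h,p)\ge H_0(\theta,p)+D_\theta H_0(\theta,p_0)\cdot h-C|h||p-p_0|-C|h|^2 .
$$
Combine these, absorb the mixed term by Young's inequality, and maximize over $p$. The result is
$$
L_0(\theta+h,v)\le L_0(\theta,v)-D_\theta H_0(\theta,p_0)\cdot h+C|h|^2,
$$
which proves (9).

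**Step 2: cancelling the linear term.** Fix $R$ and $y$, and write $\rho=\rho(R)\le\sqrt N/2$. The set
$$
Z=\{A(z-y)+k:\ z\in B_R,\ k\in\mathbb Z^N\}
$$
is closed, and every point of $\mathbb R^N$ is within distance $\rho$ of it.

We claim that $0$ lies in the convex hull of the compact set $Z\cap B_{2\rho}$. Otherwise some unit vector $e$ satisfies $e\cdot h>0$ on that set. But there is $h\in Z$ with $|h+\rho e|\le\rho$. This point has $|h|\le2\rho$ and $e\cdot h\le0$, a contradiction.

Thus there is a convex combination $\sum\lambda_ih_i=0$ with $h_i=A(z_i-y)+k_i$, $|z_i|\le R$ and $|h_i|\le2\rho$. By periodicity and (9), for all $x$ and $v$,
$$
\sum_i\lambda_iL(x+z_i,v)=\sum_i\lambda_i\mathbf L\big(A(x+y)+h_i,v\big)\le L(x+y,v)+C\rho^s .
$$
So $(R,C\rho(R)^s)$ is admissible for every $R$, and Proposition 9 concludes the proof. ∎

## 5. The covering radius

The next estimates are classical; see [BGW] for the upper bound when $d=1$. We include a proof.

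**Lemma 10.** *If $N>d$, then $\rho(R)\ge cR^{-1/\tau_0}$ for $R\ge1$. If $A$ is $\tau$-Diophantine, then $\rho(R)\le CR^{-1/\tau}$ for $R>0$.*

*Proof.* Let $R\ge1$ and $\rho(R)<r\le\sqrt N$. The set $AB_R$ is covered by $C(R/r)^d$ balls of radius $r$, and the doubled balls cover $\mathbb T^N$. Comparing volumes gives $1\le CR^dr^{N-d}$, which proves the first claim.

For the second, let $n\ge1$ be an integer. Let $F$ be the product over $j$ of the Jackson kernels $(\sin\pi n\theta_j/\sin\pi\theta_j)^4$, normalized to have mean $1$. Then $F\ge0$ and $\int_{\mathbb T^N}FS\le Cn^{-2}$. Both $F$ and $FS$ are trigonometric polynomials of degree at most $2n$ in each variable.

Fix a Schwartz function $\phi\ge0$ on $\mathbb R^d$ with integral $1$ and Fourier support in $B_{1/2}$. Put $r=\kappa^{-1}(2n\sqrt N)^\tau$, so that $r|A^{\mathsf T}k|\ge1$ whenever $0<|k|_\infty\le2n$. For $Q\in\{F,FS\}$ and $\psi\in\{\phi,|z|^2\phi\}$, all nonzero Fourier modes of $Q$ then drop out:
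$$
\int_{\mathbb R^d} Q(rAz-\theta)\psi(z)\,dz=\int_{\mathbb T^N}Q\ \int_{\mathbb R^d}\psi .
$$
So $F(rAz-\theta)\phi(z)\,dz$ is a probability measure under which $n^2S(rAz-\theta)+|z|^2$ has mean at most $C$. Some $z$ therefore satisfies $|z|\le C$ and $\|A(rz)-\theta\|\le C/n$. Hence $\rho(Cn^\tau)\le C/n$ for all $n$. The claim follows because $\rho$ is bounded and nonincreasing. ∎

## 6. The lower bounds

In this section $N>d$, so $\rho(R)>0$ for all $R$. Write $D_R=B_R+\ker A$.

**Lemma 11.** *Fix $\theta_*\in\mathbb R^N$ and put $\vartheta(x)=Ax-\theta_*$. For every $R>0$ there is $y\in\mathbb R^d$ with the following properties.*

* (i) *$\|\vartheta\|\ge\rho(R)/2$ on $y+D_R$.*
* (ii) *Let $\beta>0$. Every curve that passes through $y$ and is not contained in $y+D_{R/2}$ satisfies $\int\|\vartheta(\gamma)\|^\beta|\dot\gamma|\ge cR$, where $c=c(A,\beta)$.*

*Proof.* Choose $\theta_0$ with $\|Az-\theta_0\|\ge\rho(R)$ for all $z\in B_R$. By density, choose $y$ with $\|\vartheta(y)+\theta_0\|\le\rho(R)/2$. This gives (i).

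For (ii), suppose first that $R\le1$. The curve has a subarc of length at least $R/2$ in $y+D_{R/2}$, where $\|\vartheta\|\ge\rho(1)/2$. This suffices.

Now let $R\ge1$. Since $|Az|\ge c\operatorname{dist}(z,\ker A)$, some real coordinate $\vartheta_j(\gamma)$ sweeps an interval $I$ of length at least $c_1R\ge c_1$, where $c_1=c_1(A)>0$. Therefore
$$
\int\|\vartheta(\gamma)\|^\beta|\dot\gamma|\ge|A|^{-1}\int_I\operatorname{dist}(w,\mathbb Z)^\beta\,dw\ge cR. \qquad∎
$$

**Proof of Theorem 3.** Let $T=t/\varepsilon$. By (F2),
$$
u^\varepsilon(\varepsilon y,t)=\varepsilon\inf_{\gamma(T)=y}\int_0^T\Big(\tfrac12|\dot\gamma|^2+V(A\gamma)\Big).
$$
Hence $0\le u^\varepsilon(\varepsilon y,t)\le tV(Ay)$, and $\inf_xu^\varepsilon(x,t)=0$ by density. The limit $u=-t\overline H(0)$ is independent of $x$, and the convergence is uniform in $x$ by Theorem 1. So $u=0$.

Let $R>0$ be the unique solution of $R=T\rho(R)^s$. Then $\mathcal E_s(\varepsilon,t)\le2\varepsilon R$. Take $y$ from Lemma 11 and consider any curve ending at $y$.

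* If it stays in $y+D_{R/2}$, then by (i) its action is at least $c_0T(\rho(R)/2)^s=c_02^{-s}R$.
* Otherwise, by (ii) with $\beta=s/2$, its action is at least $\int\sqrt{2V(A\gamma)}\,|\dot\gamma|\ge cR$.

Thus $u^\varepsilon(\varepsilon y,t)\ge c\varepsilon R\ge \frac c2\,\mathcal E_s(\varepsilon,t)$. ∎

**Proof of Corollary 4.** For part 1, take $R=(t/\varepsilon)^{\tau/(s+\tau)}$ and use Lemma 10.

For part 2, let $R_0=(t/\varepsilon)^{\tau_0/(s+\tau_0)}\ge1$. If $R\ge R_0$, then $\varepsilon R\ge\varepsilon R_0$. If $R\le R_0$, then $t\rho(R)^s\ge t\rho(R_0)^s\ge c\varepsilon R_0$. So $\mathcal E_s\ge c\varepsilon R_0$.

For part 3, the inequality $|A^{\mathsf T}k|\le|k|^{-\tau}$ confines each column of $A$ to a slab of width $2|k|^{-1-\tau}$. Within a bounded set of matrices, this event has measure $O(|k|^{-(1+\tau)d})$. This is summable over $k\in\mathbb Z^N\setminus\{0\}$ when $\tau>\tau_0$. The Borel–Cantelli lemma and parts 1 and 2 finish the proof. ∎

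**Proof of Theorem 5.** Decompose $\theta\in\mathbb R^N$ as $\theta=A\xi(\theta)+\theta^\perp$, with $\theta^\perp$ orthogonal to $A\mathbb R^d$. Since $N-d\le d$, there is a linear isometric embedding $J:(A\mathbb R^d)^\perp\to\mathbb R^d$. Let $\chi$ be a smooth cutoff on $\mathbb R^N$, supported in $B_{1/4}$ and equal to $1$ on $B_{1/8}$. On $[-\frac12,\frac12)^N$ define
$$
b(\theta)=\chi(\theta)J\theta^\perp,\qquad
\Psi(\theta)=\chi(\theta)\,\xi(\theta)\cdot\frac{J\theta^\perp}{|\theta^\perp|},
$$
with $\Psi=0$ where $\theta^\perp=0$. Extend both periodically.

Let $\phi\ge0$ be smooth, convex, superlinear, and zero on $B_1$. Set
$$
\mathbf H(\theta,p)=\phi(p)+b(\theta)\cdot p-S(\theta).
$$
Its Legendre transform satisfies
$$
\mathbf H^*(\theta,v)\ge|v-b(\theta)|+S(\theta),\qquad \mathbf H^*(0,0)=0. \tag{10}
$$
For $g=0$ it follows that $u^\varepsilon(0,t)=0$, and so $u=0$.

Let $T=t/\varepsilon$, and let $R$ solve $R=T\rho(R)$. Then $\mathcal E_1(\varepsilon,t)\le2\varepsilon R$, and $R\to\infty$ as $T\to\infty$. Take $y$ from Lemma 11 with $\theta_*=0$. By (F2), it suffices to show that for large $R$ every curve of duration $T$ ending at $y$ has $\int\mathbf H^*(A\gamma,\dot\gamma)\ge cR$.

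By (10), $S(\theta)|v|\le C\,\mathbf H^*(\theta,v)$. So Lemma 11(ii), with $\beta=2$, handles curves not contained in $y+B_{R/2}$.

For the remaining curves, put $\psi(x)=\Psi(Ax)$. For each $k\in\mathbb Z^N$, the vector $(Ax-k)^\perp=-k^\perp$ does not depend on $x$. Hence $\psi$ is smooth, and both $\psi$ and $D\psi$ are bounded. We claim that for large $R$,
$$
D\psi(x)\cdot b(Ax)+CS(Ax)\ge\rho(R)/2\qquad\text{on }y+B_{R/2}. \tag{11}
$$
If $\|Ax\|\ge\frac18$, this holds for a large fixed $C$. Otherwise, write $\theta=Ax-k$ with $|\theta|<\frac18$. Then $D\psi(x)\cdot b(Ax)=|\theta^\perp|$. Also $\theta^\perp\equiv A(x-\xi(\theta))$ modulo $\mathbb Z^N$, and $x-\xi(\theta)\in y+B_R$ for large $R$. Lemma 11(i) gives $|\theta^\perp|\ge\rho(R)/2$, proving (11).

Along a curve in $y+B_{R/2}$, (10) and (11) imply
$$
\rho(R)/2\le\frac d{dr}\psi(\gamma)+C\,\mathbf H^*(A\gamma,\dot\gamma).
$$
Integrating gives $R/2\le2\sup|\psi|+C\int\mathbf H^*(A\gamma,\dot\gamma)$. For large $R$ this is the required bound. ∎

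## 7. The one-dimensional model

**Proof of Theorem 6.** We have $V:=V_\alpha=(2S(\cdot-\theta_*))^\alpha$ with $\theta_*=(\frac14,\frac14)$. The lower bound is Corollary 4(2) with $s=2\alpha$. For $\alpha\le1$, the upper bound is Corollary 4(1). So let $\alpha>1$. As in [HTZ, TZZ], we use conservation of energy and a Fourier estimate.

**Step 1: an ergodic bound uniform in the energy.** For $e>0$, let $F_e=\sqrt{2(e+V)}\in C^2(\mathbb T^2)$, with mean $\overline F_e$. Away from $\theta_*$,
$$
|D^2F_e|\le C\big(|D^2V|V^{-1/2}+|DV|^2V^{-3/2}\big)\le C\|\theta-\theta_*\|^{\alpha-2}.
$$
Since $\alpha>1$, the norm $\|D^2F_e\|_{L^2}$ is bounded uniformly in $e$.

For $2^j\le|k|<2^{j+1}$, the numbers $k\cdot A$ are $c2^{-j}$-separated from each other and from $0$. So the sum of $|k\cdot A|^{-2}$ over this range is at most $C4^j$, and $\sum_{k\ne0}|k|^{-4}|k\cdot A|^{-2}<\infty$. By Cauchy–Schwarz, uniformly in $a,b,e$,
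$$
\Big|\int_a^b\big(F_e(Ax)-\overline F_e\big)\,dx\Big|\le\sum_{k\ne0}\frac{|\widehat F_e(k)|}{\pi|k\cdot A|}\le C. \tag{12}
$$

**Step 2: the action.** Let $m_0(T,a,b)$ be the minimal action for the Lagrangian $\frac12v^2+V(Ax)$, and put
$$
\ell(T,\xi)=\sup_{e>0}\big(|\xi|\overline F_e-eT\big)\ge0 .
$$
We show that for $T\ge1$ and $R=T^{1/(2\alpha+1)}\in[1,T]$,
$$
-C\le m_0(T,a,b)-\ell(T,b-a)\le CR. \tag{13}
$$
The first inequality follows from $\frac12v^2+V\ge F_e|v|-e$ and (12).

For the second, we may assume $a\le b$. By Lemma 10, every closed interval of length $2R$ contains a point $x_*$ with $TV(Ax_*)\le CTR^{-2\alpha}=CR$.

If $b-a<2R$, take such a point within distance $R$ of $a$. Travel to it at constant speed in time $R/2$, wait there, and travel to $b$ in time $R/2$. The action is at most $CR$.

If $b-a\ge2R$, take $x_*\in[a,b]$. The curve from $a$ to $b$ with speed $F_e(Ax)$ has duration $T_e=\int_a^bF_e(Ax)^{-1}dx$ and action $\int_a^bF_e(Ax)\,dx-eT_e$. If $T_e=T$ for some $e>0$, then (12) gives $m_0\le\ell+C$. Otherwise $T_e<T$ for all $e>0$, since $T_e$ is continuous and tends to $0$ as $e\to\infty$. Inserting a pause of length $T-T_e$ at $x_*$ gives $m_0\le\ell+C+eT+CR$. Letting $e\to0$ proves (13).

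**Step 3: conclusion.** The function $\ell$ is positively $1$-homogeneous. So (F2) and (13), with $T=t/\varepsilon$, give
$$
\Big|u^\varepsilon(x,t)-\inf_y\{g(y)+\ell(t,x-y)\}\Big|\le C\varepsilon\,(t/\varepsilon)^{1/(2\alpha+1)}.
$$
Letting $\varepsilon\to0$ identifies the infimum with $u(x,t)$. ∎

## 8. Riemannian metrics

**Proof of Corollary 7.** Put $\mathsf d_\varepsilon(x,y)=\varepsilon\,\mathsf d(x/\varepsilon,y/\varepsilon)$. Choose $\lambda$, independent of $\varepsilon$, with $\lambda^{-1}|x-y|\le\mathsf d_\varepsilon(x,y)\le\lambda|x-y|$. For $\mathbf H=\frac12G^{-1}p\cdot p$, formula (F2) reads
$$
u^\varepsilon(x,t)=\min_z\Big\{g(z)+\frac{\mathsf d_\varepsilon(z,x)^2}{2t}\Big\}.
$$
Given $x\ne y$, take $t=|x-y|$ and $g(z)=\lambda^2\min(|z-y|,t)$. We have
$$
\mathsf d_\varepsilon(z,x)^2\ge\mathsf d_\varepsilon(y,x)^2-2\lambda^2t|z-y|
\quad\text{and}\quad \mathsf d_\varepsilon(y,x)^2\le\lambda^2t^2 ,
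$$
so the minimum is attained at $z=y$.

Hence $\mathsf d_\varepsilon$ converges pointwise to a distance $\mathsf d_0$. The limit is translation invariant because the effective equation is, and it is homogeneous by scaling. So it comes from a norm $|\cdot|_{\rm st}$. Theorem 2 with $\varepsilon=1$ gives
$$
|\mathsf d(x,y)^2-\mathsf d_0(x,y)^2|\le Ct\,\mathcal E_2(1,t).
$$
Dividing by $\mathsf d(x,y)+\mathsf d_0(x,y)\ge t/\lambda$ proves the upper bound.

The example has frequency matrix $(0\,|\,A)$, which has the same covering radius as $A$. Since $S\ge0$ and $S(0)=0$, we have $|(T,0)|_{\rm st}=T$. Let $R$ solve $R=T\rho(R)^2$, and take $y$ from Lemma 11 with $\theta_*=0$. Consider a curve $(\gamma_0,\gamma)$ from $(0,y)$ to $(T,y)$.

* If $\gamma$ stays in $y+D_{R/2}$, the length is at least $T\sqrt{1+\rho(R)^2}\ge T+cR$.
* Otherwise, by Cauchy–Schwarz and Lemma 11(ii), the length is at least $\int\big(|\dot\gamma_0|+\sqrt{S(A\gamma)}\,|\dot\gamma|\big)\ge T+cR$.

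Since $\mathcal E_2(1,T)\le2R$, the order of the upper bound is attained for every $T>0$. ∎
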